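\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[font=small]{caption}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ft}{\mathbb{F}_2}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
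\newcommand{\fn}{\mathfrak{n}}
\newcommand{\preg}{\mathfrak{p}^{\mathrm{reg}}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Flag}{\mathrm{Flag}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\fl}{fl}
\DeclareMathOperator{\cd}{cd}

\title{The Largest Transverse Spheres in Full Flag Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the largest dimension of a transverse sphere in the full flag manifold of every quasi-split simple real Lie group. The only obstruction is of Borsuk--Ulam type, and the optimum is attained by the unit sphere of a linear space of regular elements. For the split classical groups, the spinor spheres of Evans and Riestenberg are optimal. For split $E_8$ they are not: we construct a transverse $15$-sphere, and there is no larger one.

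As an application, we bound the mod $2$ cohomological dimension of Borel Anosov subgroups. In $\SL(d,\R)$ the bound depends only on the power of $2$ dividing $d-1$, $d$ or $d+1$. We also prove, for every semisimple real Lie group, that a self-opposite flag manifold without Property (I) contains a transverse $2$-sphere. These results answer three questions of Evans and Riestenberg.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be a non-compact semisimple real Lie group, and let $\Flag(G)$ be its quotient by a minimal parabolic subgroup. Two flags are \emph{transverse} if their stabilizers are opposite. A \emph{transverse $m$-sphere} is a continuous map $\Sph^m\to\Flag(G)$ taking distinct points to transverse flags. Transverse balls, transverse subsets, and their analogues in self-opposite partial flag manifolds are defined in the same way.

The Gromov boundary of a Borel Anosov subgroup of $G$ embeds in $\Flag(G)$ as a transverse subset \cite{GW12}. Any bound on the size of transverse subsets therefore restricts these subgroups. Sambarino asked whether all Borel Anosov subgroups of $\SL(d,\R)$ are virtually free or surface groups. This was confirmed for many $d\not\equiv 0,\pm1 \bmod 8$ by Canary--Tsouvalas \cite{CT20}, Tsouvalas \cite{Tso20} and Dey \cite{Dey25}; Dey's proof shows that a transverse circle cannot be enlarged locally.

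Evans and Riestenberg \cite{ER25} discovered that the other values of $d$ behave very differently. They used spinors to build transverse spheres of unbounded dimension in full flag manifolds of split groups. They then asked the following, for $\SL(d,\R)$ in particular \cite[Section 11]{ER25}.

\begin{question}\label{q:main}
What is the largest dimension of a transverse sphere in $\Flag(G)$?
\end{question}

For $\SL(d,\R)$ with $d\equiv0,\pm1\bmod 8$, they obtained the answer when $d\in\{7,8,15,16\}$. We answer Question \ref{q:main} whenever $G$ is simple and \emph{quasi-split}, that is, whenever its minimal parabolic subgroups are solvable. This class includes all split groups and all complex groups.

\subsection{Main Results}

Write a positive integer as $n=2^{\nu}\cdot(\text{odd})$ with $\nu=4a+b$ and $0\le b\le 3$, and set
\[
h(n)=h_\R(n)=8a+2^b-1,\qquad h_\C(n)=2\nu+1 .
\]
Thus $h(n)+1$ is the Radon--Hurwitz number of $n$. We also write $\varphi(m)$ for the number of integers $0<i\le m$ with $i\equiv 0,1,2,4\bmod 8$. Then
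\begin{equation}\label{eq:phi}
m\le h(n)\iff 2^{\varphi(m)}\mid n,\qquad\qquad m\le h_\C(n)\iff 2^{\lfloor m/2\rfloor}\mid n .
\end{equation}
Let $\g=\fk\oplus\fp$ be a Cartan decomposition of the Lie algebra of $G$, and let $\preg$ be the set of regular elements of $\fp$. For $\SL(d,\R)$, these are the traceless symmetric matrices with distinct eigenvalues.

\begin{theorem}\label{thm:main}
Let $G$ be a quasi-split simple real Lie group, let $s(G)$ be as in Table \ref{table}, and let $m\ge1$. The following are equivalent:
\begin{enumerate}[label=(\alph*)]
\item $\Flag(G)$ contains a transverse $m$-sphere.
\item $\Flag(G)$ contains a transverse closed $m$-ball.
\item There is an $(m+1)$-dimensional linear subspace of $\fp$ whose non-zero elements are all regular.
\item There is an odd continuous map $\Sph^m\to\preg$.
\item $m\le s(G)$.
\end{enumerate}
Moreover, a transverse sphere of dimension $s(G)$ is never nullhomotopic, and it is not contained in a larger transverse subset.
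\end{theorem}

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|l|l|}\hline
& $G$ & $s(G)$\\\hline
Split & $\SL(d,\R)$ & $\max\{1,\,h(\lfloor d/2\rfloor),\,h(\lceil d/2\rceil)\}$\\
& $\SO_0(p,p+1)$ & $\max\{1,\,h(p),\,h(p+1)\}$\\
& $\Sp(2p,\R)$ & $1$\\
& $\SO_0(p,p)$, $p$ even & $h(p)$\\
& $\SO_0(p,p)$, $p\equiv1\bmod4$ & $h(p-1)$\\
& $\SO_0(p,p)$, $p\equiv3\bmod4$ & $h(a_p)$\\
& $G_2,\ F_4,\ E_6,\ E_7,\ E_8$ & $3,\ 3,\ 3,\ 1,\ 15$\\\hline
Complex & $\SL(d,\C)$ & $\max\{2,\,h_\C(\lfloor d/2\rfloor),\,h_\C(\lceil d/2\rceil)\}$\\
& $\SO(2p+1,\C)$ & $\max\{2,\,h(p),\,h(p+1)\}$\\
& $\Sp(2p,\C)$ & $2$\\
& $\SO(2p,\C)$ & $\max\{2,\,h(p-1),\,h(p),\,h(p+1)\}$\\
& $G_2^\C,\ F_4^\C,\ E_6^\C,\ E_7^\C,\ E_8^\C$ & $3,\ 3,\ 3,\ 2,\ 15$\\\hline
Others & $\SU(p,p)$ & $h_\C(p)$\\
& $\SU(p,p+1)$ & $\max\{h_\C(p),\,h_\C(p+1)\}$\\
& $\SO_0(p,p+2)$ & $\max\{2,\,h(p),\,h(p+1),\,h(p+2)\}$\\
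& $E_{6(2)}$ & $3$\\\hline
\end{tabular}
\caption{The answer to Question \ref{q:main} for quasi-split simple groups. For $\SO_0(p,p)$ and $\SO(2p,\C)$ we assume $p\ge4$. The integer $a_p$ is the largest power of $2$ that is a \emph{proper} divisor of $p+1$.}
\label{table}
\end{table}

The first row of the table settles the first two questions of \cite[Section 11]{ER25}.

\begin{corollary}
Let $m\ge2$. Then $\Flag(\R^d)$ contains a transverse $m$-sphere if and only if $d\equiv 0,\pm1\bmod 2^{\varphi(m)+1}$. The least such $d$ is $2^{\varphi(m)+1}-1$.
\end{corollary}

For instance, transverse $4$-spheres first appear when $d=15$, and transverse $8$-spheres when $d=31$. For each split group other than $E_8$, the value $s(G)$ is attained by a circle or by a sphere from \cite{ER25}. For $E_8$, that paper gives a $7$-sphere, and a new construction is needed.

\begin{theorem}[Theorem \ref{thm:E8}]
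Let $\Spin(16)$ act on the full flag manifold of split $E_8$ through a maximal compact subgroup. For any flag $F$ and any $x_0\in\Sph^{15}\subset\R^{16}$, the map $x\mapsto (xx_0^{-1})\cdot F$ is a transverse $15$-sphere.
\end{theorem}

\subsection{Connection with Anosov Subgroups}

The boundary of a hyperbolic group can have large dimension without containing a sphere of large dimension. Our next result applies to all compact transverse sets. We write $\dim_{\Ft}$ and $\cd_{\Ft}$ for the cohomological dimensions over $\Ft$ of compact spaces and of groups.

\begin{theorem}\label{thm:cd}
Let $G$ be split and simple. Set $q=16$ if $G$ has type $E_8$, and $q=2^{\varphi(s(G))}$ otherwise. Every compact transverse subset $\Lambda\subset\Flag(G)$ satisfies $\dim_{\Ft}\Lambda\le q-1$. Every torsion-free Borel Anosov subgroup $\Gamma<G$ satisfies $\cd_{\Ft}\Gamma\le q$.
\end{theorem}

If $s(G)\le7$ or $G$ is exceptional, then $q-1=s(G)$, so the bound on $\Lambda$ is sharp. For $\SL(d,\R)$ we obtain $\cd_{\Ft}\Gamma\le4$ when $d\equiv7,8,9\bmod16$, and $\cd_{\Ft}\Gamma\le8$ when $d\equiv15,16,17\bmod32$. By comparison, the bounds of \cite{CT20}, which concern the integral cohomological dimension, grow linearly with $d$. For manifold groups our bound is logarithmic for every $d$.

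\begin{theorem}\label{thm:manifold}
Let $N$ be a closed negatively curved $n$-manifold such that $\pi_1N$ has a Borel Anosov representation into a quasi-split simple group $G$.
\begin{enumerate}[label=(\alph*)]
\item We have $n\le s(G)+1$. For $G=\SL(d,\R)$, this gives $n\le 2\log_2(d+1)$.
\item Suppose $G$ is $\SL(d,\R)$ or the split adjoint group $E_8$. If $n=s(G)+1$ and $4\mid n$, then $\chi(N)=0$.
\end{enumerate}
\end{theorem}

For example, no closed hyperbolic manifold of dimension at least $4$ has a Borel Anosov representation into $\SL(d,\R)$ when $d\equiv7,8,9\bmod16$.

Finally, we consider all real forms and all self-opposite flag manifolds $\F_\Theta$. Dey's method was formalized in \cite{DGR24} as \emph{Property (I)}, recalled in Section \ref{sec:I}. This property forces $\Theta$-Anosov subgroups to be virtually free or surface groups. The third question of \cite[Section 11]{ER25} asks whether its failure always produces a transverse $2$-sphere. It does.

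\begin{theorem}\label{thm:I}
A self-opposite flag manifold of a semisimple real Lie group has Property (I) if and only if it contains no transverse $2$-sphere.
\end{theorem}

\subsection{Relation to Earlier Work}

For $\SL(d,\R)$, condition (c) of Theorem \ref{thm:main} is the classical problem of eigenvalue crossing in linear families of symmetric matrices. It was studied by Lax \cite{Lax82} and solved by Friedland--Robbin--Sylvester \cite{FRS84}, whose obstruction applies to odd maps. The equivalence of (c), (d) and (e) in that case is theirs. We reduce the transversality problem to condition (d), and solve both problems in all quasi-split types. The topological input is Adams' computation of the $K$-theory of projective spaces \cite{Ada62}. Adams' work has also been applied to compact quotients of homogeneous spaces by Kassel--Morita--Tholozan \cite{KMT26}.

The spheres we use for classical groups are those of \cite{ER25} and their unitary analogues. The proof of Theorem \ref{thm:cd} uses the deleted product method of van Kampen and Wu \cite{Wu65}.

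For split groups, Theorem \ref{thm:I} is stated in \cite{ER25}. Kassel--Nolte \cite[Theorem G]{KN26} found that the $E_7$ case there overlooks the simple roots $2$ and $5$, and they obtained restrictions on Anosov subgroups of the non-split Hermitian groups of tube type and odd rank. Theorem \ref{thm:list} below shows that, with these additions, the list of flag manifolds with Property (I) is complete.

\subsection{Structure of the Paper}

Section \ref{sec:prelim} relates transverse pairs to regular elements. Section \ref{sec:upper} proves the upper bounds. Section \ref{sec:construct} constructs the spheres and completes the proof of Theorem \ref{thm:main}. Theorems \ref{thm:cd} and \ref{thm:manifold} are proved in Section \ref{sec:anosov}, and Theorem \ref{thm:I} in Section \ref{sec:I}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Flag Manifolds and Regular Elements}

Let $G$ be connected and semisimple with finite center. We refer to \cite{Kna02} for structure theory. Let $K$ be the maximal compact subgroup with Lie algebra $\fk$. Fix a maximal abelian subspace $\fa\subset\fp$ and an open Weyl chamber $\fa^+$. Let $w_0$ be the longest element of the Weyl group, and let $M=Z_K(\fa)$, with Lie algebra $\fm$. The group $G$ is split when $\fm=0$ and quasi-split when $\fm$ is abelian. Table \ref{table} lists all quasi-split simple groups up to local isomorphism. The conditions in Theorem \ref{thm:main} depend only on $\g$.

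Each $H\in\fp$ defines a parabolic subgroup
\[
P_H=\{g\in G: e^{-tH}ge^{tH}\text{ is bounded as }t\to+\infty\},
\]
and $P_{-H}$ is opposite to $P_H$. The element $H$ is regular when $P_H$ is minimal. We then write $\fl(H)\in\Flag(G)=K/M$ for the flag fixed by $P_H$. The map $(kM,H)\mapsto\Ad(k)H$ is a diffeomorphism $K/M\times\fa^+\to\preg$. Hence $\fl\colon\preg\to\Flag(G)$ is a homotopy equivalence, and
\begin{equation}\label{eq:flip}
\fl(H)=kM\quad\Longrightarrow\quad \fl(-H)=kw_0M .
\end{equation}
The flags transverse to a given flag form a contractible open cell.

\subsection{From Transverse Pairs to Odd Maps}

\begin{lemma}[Straightening]\label{lem:straight}
There is a continuous map $v$ from the space of transverse pairs in $\Flag(G)$ to $\preg$ such that $v(y,x)=-v(x,y)$, and such that $\fl\circ v$ is homotopic to the projection $(x,y)\mapsto x$.
\end{lemma}

\begin{proof}
Choose $H_0\in\fa^+$ with $w_0H_0=-H_0$. A transverse pair $(x,y)$ spans a unique maximal flat in the symmetric space $G/K$. This flat carries a unique parallel vector field that is $G$-conjugate to $H_0$ and points into the chamber at infinity $x$. Exchanging $x$ and $y$ preserves the flat and negates the vector field.

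Let $z$ be the point of the flat nearest to $o=eK$. Define $v(x,y)\in T_o(G/K)=\fp$ by parallel transporting the value of the vector field at $z$ along the geodesic from $z$ to $o$. This is continuous and odd. Parallel transport along a geodesic is induced by elements of $G$, so the vector remains regular along the way. The chambers into which it points give the homotopy.
\end{proof}

\begin{corollary}\label{cor:odd}
A transverse sphere $\xi\colon\Sph^m\to\Flag(G)$ yields an odd map $\Sph^m\to\preg$. If $\xi$ is nullhomotopic, it yields an odd map $\Sph^{m+1}\to\preg$.
\end{corollary}

\begin{proof}
Use $x\mapsto v(\xi(x),\xi(-x))$. If $\xi$ is nullhomotopic, then so is this map. Extend it over the upper hemisphere of $\Sph^{m+1}$ by a nullhomotopy, and over the lower hemisphere by oddness.
\end{proof}

\section{Upper Bounds via Involutions}\label{sec:upper}

In this section we prove that (d) implies (e) in Theorem \ref{thm:main}. Let $\hat K\to K$ be a connected finite cover, and let $\hat M$ be the preimage of $M$. A \emph{lift of $w_0$} is an element of $\hat K$ that normalizes $\fa$ and acts on it as $w_0$.

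\subsection{Equivariant Maps to the Compact Group}

\begin{lemma}\label{lem:involution}
Let $G$ be quasi-split and let $u\colon\Sph^m\to\preg$ be odd and continuous. Suppose $m\ge3$, or $m=2$ and $G$ is split. Then there are a lift $w$ of $w_0$ with $w^2=1$ and a lift $\psi\colon\Sph^m\to\hat K$ of $\fl\circ u$ such that
\begin{equation}\label{eq:equiv}
\psi(-x)=\psi(x)w .
\end{equation}
\end{lemma}

\begin{proof}
The identity component $\hat M^0$ is a torus, which is trivial if $G$ is split. Thus $\pi_{m-1}(\hat M)=0$, and $\fl\circ u$ has a lift $\psi_0\colon\Sph^m\to\hat K$. By \eqref{eq:flip}, each $c(x)=\psi_0(x)^{-1}\psi_0(-x)$ is a lift of $w_0$. Since $\Sph^m$ is simply connected, we can write $c(x)=we^{b(x)}$, where $w$ is a fixed lift of $w_0$ and $b\colon\Sph^m\to\fm$ is continuous.

Let $\sigma=\Ad(w^{-1})|_\fm$. The relation $c(x)c(-x)=1$ reads
\[
w^2\exp\big(\sigma b(x)+b(-x)\big)=1 .
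\]
It follows that $w^2\in\hat M^0$, so $\sigma^2=1$. It also follows that $\sigma b(x)+b(-x)$ takes values in a discrete set, so it equals a constant $b_0$. Replacing $x$ by $-x$ and applying $\sigma$ gives $\sigma b_0=b_0$. Replace $w$ by $we^{b_0/2}$ and $b$ by $b-b_0/2$. Now $w^2=1$ and $\sigma b(-x)=-b(x)$. The map $\psi(x)=\psi_0(x)e^{\sigma b(x)/2}$ satisfies
\[
\psi(-x)=\psi_0(x)\,w\,e^{b(x)}e^{-b(x)/2}=\psi_0(x)\,e^{\sigma b(x)/2}\,w=\psi(x)w.\qedhere
\]
\end{proof}

Let $L$ be the tautological line bundle on $\RP^m$.

\begin{fact}[{Adams \cite[Section 7]{Ada62}}]\label{fact:adams}
The class $L-1$ has order $2^{\varphi(m)}$ in $\widetilde{\mathrm{KO}}(\RP^m)$. Its complexification has order $2^{\lfloor m/2\rfloor}$ in $\widetilde{\mathrm{K}}(\RP^m)$.
\end{fact}

For an involution $w$ and a representation $V$ over $\K\in\{\R,\C\}$, let $r(V)$ be the dimension over $\K$ of the $(-1)$-eigenspace of $w$.

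\begin{lemma}\label{lem:adams}
Suppose $\psi\colon\Sph^m\to\mathrm{GL}(V)$ is continuous and satisfies \eqref{eq:equiv}, where $w^2=1$ and $r(V)\neq0$. Then $m\le h_\K(r(V))$.
\end{lemma}

\begin{proof}
The quotient of $\Sph^m\times V$ by $(x,e)\sim(-x,we)$ is the sum of a trivial bundle and $r(V)$ copies of $L\otimes\K$. The map $(x,e)\mapsto\psi(x)e$ trivializes it. Apply Fact \ref{fact:adams} and \eqref{eq:phi}.
\end{proof}

\subsection{Counting Eigenvalues}

Let $V$ be a representation of $G$. An involutive lift $w$ of $w_0$ permutes the $\fa$-weight spaces of $V$ according to $w_0$. If the weight spaces that it preserves have total dimension $n_0$, then
\begin{equation}\label{eq:count}
\tfrac12(\dim V-n_0)\ \le\ r(V)\ \le\ \tfrac12(\dim V+n_0).
\end{equation}
From now on, classical groups are the matrix groups of Table \ref{table}.

\begin{proposition}[Split Groups]\label{prop:split}
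Let $G$ be split and simple, and let $w\in K$ be an involutive lift of $w_0$. There is a real representation $V$ of $K$ with $r(V)\ne0$ and $h(r(V))\le s(G)$.
\end{proposition}

\begin{proof}
For $\SL(d,\R)$, the standard representation has $r\in\{\lfloor d/2\rfloor,\lceil d/2\rceil\}$ by \eqref{eq:count}. For $\SO_0(p,p+1)$, it has $r\in\{p,p+1\}$.

For $\Sp(2p,\R)$, no such $w$ exists. Indeed, if $e$ is a weight vector of the standard representation, then $we$ has the opposite weight, so $\omega(e,we)\neq0$. But $w^2=1$ gives $\omega(e,we)=\omega(we,e)=-\omega(e,we)$.

For $\SO_0(p,p)$, the standard representation has $r=p$ when $p$ is even, and $p-1\le r\le p+1$ when $p$ is odd. This suffices unless $p\equiv3\bmod4$ and $r=p+1$. In that case write $r=r_1+r_2$, according to the two standard representations of $K=\SO(p)\times\SO(p)$. As $r_i\le p$, both are non-zero. A power of $2$ dividing both is a proper divisor of $p+1$. Hence $h(r_i)\le h(a_p)$ for some $i$.

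For $G_2,F_4,E_6$, use the real representations of dimensions $7,26,27$. They have $n_0=1,2,3$ respectively. In the last case, the weights fixed by $w_0$ are the three that vanish on the Cartan subalgebra of $F_4$. So $r$ lies in $[3,4]$, $[12,14]$ or $[12,15]$, and $h(r)\le3$.

For $E_7$ and $E_8$, use the adjoint representation. Here $w$ exchanges opposite root spaces and acts by $-1$ on $\fa$. So $r=63+7=70$ for $E_7$, and $r=120+8=128$ for $E_8$. Finally, $h(70)=1$ and $h(128)=15$.
\end{proof}

\begin{proposition}\label{prop:upper}
Let $G$ be quasi-split and simple. There is no odd continuous map $\Sph^m\to\preg$ with $m>s(G)$.
\end{proposition}

\begin{proof}
Suppose there is one. Then $m\ge2$. If $G$ is split, this contradicts Lemmas \ref{lem:involution} and \ref{lem:adams} and Proposition \ref{prop:split}.

If $G=\SU(p,p)$ with $p$ odd, identify $\fp$ with the complex $p\times p$ matrices. Regular elements are invertible, so the determinant gives an odd map $\Sph^2\to\C\setminus\{0\}$. This contradicts the Borsuk--Ulam theorem.

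In the remaining cases $s(G)\ge2$. So $m\ge3$, and Lemma \ref{lem:involution} provides $w$ and $\psi$. For $\Sp(2p,\C)$ there is no such $w$, as above. For the other classical groups, \eqref{eq:count} gives the following values for the standard representation:
\begin{center}
\begin{tabular}{lll}
$\SL(d,\C)$: & $r\in\{\lfloor d/2\rfloor,\lceil d/2\rceil\}$, & $\K=\C$;\\
$\SU(p,q)$, $p\le q$: & $p\le r\le q$, & $\K=\C$;\\
$\SO_0(p,p+2)$: & $p\le r\le p+2$, & $\K=\R$;\\
$\SO(2p+1,\C)$: & $p\le r\le p+1$, & $\K=\R$;\\
$\SO(2p,\C)$: & $p-1\le r\le p+1$, & $\K=\R$.
\end{tabular}
\end{center}
In the last two rows we may take $\K=\R$ because the standard representation is the complexification of a real representation of $K$. The same holds for the representations of $G_2^\C,F_4^\C,E_7^\C,E_8^\C$ of dimensions $7,26,133,248$, for which $r$ is as in Proposition \ref{prop:split}. In each case Lemma \ref{lem:adams} gives $m\le s(G)$.

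Now let $G=E_6^\C$ be simply connected, so that $m\ge4$. The element $w$ exchanges the $72$ root spaces in pairs and fixes a $2$-dimensional subspace of the Cartan subalgebra. Its centralizer in $K$ therefore has dimension $38$. The compact Lie algebra $\fk$ has two classes of inner involutions, with fixed subalgebras of dimensions $38$ and $46$, and the center of $K$ has odd order. Hence $w$ is conjugate to the element $-1$ of a root subgroup $\SU(2)<K$, whose centralizer also has dimension $38$.

A root subgroup generates $\pi_3(K)$. So there is a class in $H^4(BK;\Z)$ restricting to $c_2\in H^4(B\SU(2);\Z)$. On the principal bundle $\Sph^m\times_{\langle w\rangle}K\to\RP^m$, this class equals $c_1(L\otimes\C)^2$, which is non-zero for $m\ge4$. But $x\mapsto[x,\psi(x)^{-1}]$ is a section of this bundle, a contradiction.

Finally, $E_{6(2)}$ is quasi-split, so its regular elements remain regular in $E_6^\C$. This case follows from the previous one.
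\end{proof}

\section{Constructing the Spheres}\label{sec:construct}

\subsection{Linear Spheres}

\begin{definition}
A \textbf{linear $m$-sphere} for $G$, of type $H_0\in\preg$, is a linear map $H\colon\R^{m+1}\to\fp$ such that $H(\Sph^m)\subset\Ad(K)H_0$ and $\fl\circ H$ is a transverse sphere.
\end{definition}

A linear $m$-sphere verifies conditions (a), (b) and (c) of Theorem \ref{thm:main}. In real rank one, the unit sphere of $\fp$ is a linear sphere. If $H_1$ and $H_2$ are linear $m$-spheres for $G_1$ and $G_2$, then $(H_1,H_2)$ is one for $G_1\times G_2$. The next lemma is a variant of the criterion for transversality-preserving maps in \cite[Section 2]{ER25}.

\begin{lemma}\label{lem:embed}
Let $G'<G$ be semisimple with $\fk'\subset\fk$ and $\fp'\subset\fp$. Let $H$ be a linear $m$-sphere for $G'$ of type $H_0$. Then $x\mapsto P_{H(x)}$ is a transverse $m$-sphere in $G/P_{H_0}$. In particular, if $H_0$ is regular in $\fp$, then $H$ is a linear sphere for $G$.
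\end{lemma}

\begin{proof}
Since $H$ is odd, $-H_0\in\Ad(K')H_0$. Given $x\ne y$ in $\Sph^m$, write $H(x)=\Ad(k)H_0$ and $H(y)=\Ad(l)(-H_0)$ with $k,l\in K'$. Transversality in $\Flag(G')$ gives $g\in G'$ with $k\in gP'_{H_0}$ and $l\in gP'_{-H_0}$. As $P'_{\pm H_0}\subset P_{\pm H_0}$, the element $g$ conjugates the opposite pair $(P_{H_0},P_{-H_0})$ to $(P_{H(x)},P_{H(y)})$.
\end{proof}

For $\K=\R$, the following spheres are those of \cite[Section 3]{ER25}. We include the short proof.

\begin{proposition}[Classical Spheres]\label{prop:classical}
Let $G$ be $\SO_0(p,q)$ with $\K=\R$, or $\SU(p,q)$ with $\K=\C$. Suppose $p\le n\le q$ and $1\le m\le h_\K(n)$. For any $d_1>\dots>d_p>0$, there is a linear $m$-sphere for $G$ whose type has non-zero eigenvalues $\pm d_1,\dots,\pm d_p$ on $\K^{p,q}$.
\end{proposition}

\begin{proof}
By the Radon--Hurwitz construction and its complex analogue \cite{ALP65}, there is an $\R$-linear map $f\colon\R^{m+1}\to\mathrm{End}(\K^n)$ with $f(x)^*f(x)=|x|^2I$. Restricting the domain and enlarging the target, we view $f(x)$ as a map $\K^p\to\K^q$. Let $D=\mathrm{diag}(d_i)$ and
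\[
H(x)=\begin{pmatrix}0&Df(x)^*\\ f(x)D&0\end{pmatrix}\in\fp .
\]
For $|x|=1$ the singular values of $f(x)D$ are the $d_i$. So the connected set $H(\Sph^m)$ lies in one regular $K$-orbit.

The flag $\fl H(x)$ is spanned by the eigenvectors $(e_i,f(x)e_i)$, taken in order. The matrix of pairings between these vectors at $x$ and at $y$ is $I-f(x)^*f(y)$. By polarization, its self-adjoint part is $(1-\langle x,y\rangle)I$. This is positive definite when $x\ne y$. Hence all leading principal minors of $I-f(x)^*f(y)$ are non-zero, and the two flags are transverse.
\end{proof}

\subsection{The Case of $E_8$}

Let $G$ be the split adjoint group of type $E_8$. Then $\fk=\mathfrak{so}(16)$, and $\fp$ is a half-spin representation, of dimension $128$. We realize $\Spin(16)$ and its Lie algebra inside the even Clifford algebra $\mathrm{Cl}^0(16)$, with the convention $x^2=-|x|^2$. Both act on $\fp$ by Clifford multiplication.

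\begin{lemma}\label{lem:anisotropic}
Let $J\in\fk$ be the Clifford product of two orthonormal vectors, and let $g=\exp(tJ)$ with $0<t\le\pi$. Then $g\cdot F$ is transverse to $F$ for \emph{every} flag $F\in\Flag(G)$.
\end{lemma}

Automorphisms of buildings with this property are called \emph{anisotropic}; see \cite{DPV13}.

\begin{proof}
Let $B$ be the Killing form.

\medskip\noindent\textbf{Step 1: an inequality for root vectors.}
Let $X\ne0$ be a root vector for a root $\alpha$ of any split Cartan subalgebra. Complete it to an $\mathfrak{sl}_2$-triple with $X^-\in\g_{-\alpha}$, so that $B(X,X^-)>0$. For all $Y\in\g$,
\[
[X,[X,Y]]=-\frac{2B(X,Y)}{B(X,X^-)}\,X .
\]
Indeed, both sides equal $-2X$ when $Y=X^-$. Since $E_8$ is simply laced, both vanish on the Cartan subalgebra and on all other root spaces. Consequently,
\begin{equation}\label{eq:extremal}
B([J,X],[J,X])=-B(J,[X,[X,J]])=\frac{2B(X,J)^2}{B(X,X^-)}\ \ge\ 0 .
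\end{equation}

\noindent\textbf{Step 2: every root vector satisfies $B(X,\Ad(g)X)<0$.}
Since $J^2=-1$ in the Clifford algebra, $(\ad J)^2=-1$ on $\fp$. On $\R^{16}$, the element $J$ rotates one plane with speed $2$ and kills its orthogonal complement. So the eigenvalues of $(\ad J)^2$ on $\fk\cong\Lambda^2\R^{16}$ are $0$ and $-4$.

Write $X=X_0+X_1+X_2$ with $(\ad J)^2X_j=-j^2X_j$, and set $q_j=|B(X_j,X_j)|$. The three summands are $B$-orthogonal, with $X_1\in\fp$ and $X_0,X_2\in\fk$. From $B(X,X)=0$ we get $q_1=q_0+q_2$, and hence $q_1>0$. Inequality \eqref{eq:extremal} says that $q_1\ge4q_2$. Therefore
\begin{align*}
B(X,\Ad(g)X)&=-q_0+q_1\cos t-q_2\cos2t\\
&=-(1-\cos t)\big(q_1-2q_2(1+\cos t)\big)\ \le\ -\tfrac12\,q_1(1-\cos t)^2\ <\ 0 .
\end{align*}

\noindent\textbf{Step 3: transversality.}
Let $\fn$ be the nilradical of the Borel subalgebra fixing $F$. By the Bruhat decomposition, the Borel subalgebras fixing $F$ and $g\cdot F$ contain a common split Cartan subalgebra. If they are not opposite, their positive systems share a root. So there is a root vector $X\in\fn\cap\Ad(g)\fn$. Both $X$ and $\Ad(g^{-1})X$ lie in $\fn$, which is $B$-isotropic. Thus $B(X,\Ad(g)X)=0$, contradicting Step 2.
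\end{proof}

\begin{theorem}\label{thm:E8}
For any $H_0\in\preg$ and $x_0\in\Sph^{15}$, the map $H(x)=(xx_0^{-1})\cdot H_0$ is a linear $15$-sphere for split $E_8$.
\end{theorem}

\begin{proof}
Clifford multiplication is linear in $x$. For $|x|=1$ we have $xx_0^{-1}\in\Spin(16)$, so $H(x)\in\Ad(K)H_0$. Given $x\neq y$ in $\Sph^{15}$, write $y=(\cos t)x+(\sin t)x'$, where $x'$ is a unit vector orthogonal to $x$ and $0<t\le\pi$. With $J=x'x^{-1}$, we have
\[
yx^{-1}=\cos t+J\sin t=\exp(tJ).
\]
So $\fl H(y)=\exp(tJ)\cdot\fl H(x)$, and Lemma \ref{lem:anisotropic} applies.
\end{proof}

\subsection{Proof of the Main Theorem}

\begin{proposition}\label{prop:lower}
Every quasi-split simple group $G$ has a linear $s(G)$-sphere.
\end{proposition}

\begin{proof}
We apply Lemma \ref{lem:embed} to suitable subgroups, named up to local isomorphism. A principal $\SL(2,\R)$ gives a linear circle in each split group. A principal $\SL(2,\C)$ gives a linear $2$-sphere in each complex group. It remains to account for the other entries of the table.

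\medskip\noindent\textbf{Orthogonal and unitary groups.}
Proposition \ref{prop:classical} handles $\SU(p,p)$, $\SU(p,p+1)$, $\SO_0(p,p+1)$, and $\SO_0(p,p)$ with $p$ even. It also handles $\SO_0(p,p+2)$ unless $p\equiv1\bmod4$. In that case $s(G)=2$, and we use $\SO_0(p-1,p-1)\times\SO_0(1,3)$.

For $\SO_0(p,p)$ with $p\equiv1\bmod4$, use $\SO_0(p-1,p-1)$. For $p\equiv3\bmod4$, let $a=a_p$ and $b=p+1-a$, which is a positive multiple of $a$. Use $\SO_0(a-1,a)\times\SO_0(b,b-1)$. In both cases we can choose the type to be $(d_1,\dots,d_{p-1},0)$ with distinct positive $d_i$. This is regular for the root system $D_p$.

\medskip\noindent\textbf{Special linear groups.}
For $\SL(d,\R)$, use $\SO_0(\lfloor d/2\rfloor,\lceil d/2\rceil)$. The type has distinct eigenvalues on $\R^d$.

\medskip\noindent\textbf{Exceptional groups.}
The groups $F_4$, $E_6$ and $E_{6(2)}$ contain split $F_4$, and hence $\SO_0(4,4)$. No restricted root of any of them vanishes identically on the Cartan subalgebra of this $F_4$. So the linear $3$-sphere of $\SO_0(4,4)$ stays regular for generic $d_i$. The group $E_8$ is covered by Theorem \ref{thm:E8}.

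For $G_2<\SO_0(3,4)$, let $\R^{3,0}\oplus\R^{0,4}$ be the $K$-invariant splitting. The pointwise stabilizer of $\R^{3,0}$ is a copy of $\Sp(1)$, acting on $\R^{0,4}\cong\mathbb{H}$ by multiplication. Its orbits in $\Flag(G_2)$ are transverse $3$-spheres \cite[Section 4]{ER25}. Since $\fp\subset\mathrm{Hom}(\R^{3,0},\R^{0,4})$, the orbit map of a regular element of $\fp$ extends linearly to $\mathbb{H}$. This is a linear $3$-sphere.

\medskip\noindent\textbf{Complex groups.}
Regular elements of a quasi-split real form remain regular in the complexification. Whenever a complex group has $s(G)>2$, Table \ref{table} shows that one of its quasi-split real forms has the same value.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Proposition \ref{prop:lower} shows that (e) implies (a), (b) and (c). Clearly (c) implies (d). By Corollary \ref{cor:odd}, (a) implies (d). So does (b), because the boundary of a transverse $m$-ball is a nullhomotopic transverse $(m-1)$-sphere. Proposition \ref{prop:upper} shows that (d) implies (e).

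By Corollary \ref{cor:odd} and Proposition \ref{prop:upper}, a transverse $s(G)$-sphere is not nullhomotopic. As observed by Dey (see \cite[Section 2]{ER25}), it then cannot lie in a larger transverse set, since it would be contained in the open cell of flags transverse to any additional point.
\end{proof}

\section{Restrictions on Borel Anosov Subgroups}\label{sec:anosov}

\subsection{Compact Transverse Sets}

In this subsection we use \v{C}ech cohomology with $\Ft$ coefficients. For a compact metrizable space $X$, the inequality $\dim_{\Ft}X\le j$ means that $H^m(X,A)=0$ for all closed $A\subset X$ and all $m>j$. We write $H^*(B\Z_2)=\Ft[t]$ and use the same letter for the image of $t$ in equivariant cohomology. For a free involution on $Y$, this is the first Stiefel--Whitney class of the associated line bundle $L$ on $Y/\Z_2$. The group $\Z_2$ acts on $X^2$ by exchanging the factors, and $\Delta_X$ denotes the diagonal.

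\begin{lemma}\label{lem:deleted}
Let $X$ be compact and metrizable. If $t^j$ vanishes on every compact invariant subset of $X^2\setminus\Delta_X$, then $\dim_{\Ft}X\le j$.
\end{lemma}

\begin{proof}
Let $0\ne a\in H^m(X,A)$, and put $Q=(X\times A)\cup(A\times X)$. Consider the restriction to the diagonal,
\[
H^*_{\Z_2}(X^2,Q)\longrightarrow H^*_{\Z_2}(\Delta_X,\Delta_X\cap Q)=H^*(X,A)[t].
\]
By Steenrod's computation \cite[Chapters VII--VIII]{SE62}, its image is spanned over $\Ft[t]$ by the classes
\[
\mathrm{St}(b)=\sum_i t^{k-i}\,\mathrm{Sq}^ib,\qquad b\in H^k(X,A).
\]
This statement passes from finite complexes to compact pairs by continuity of \v{C}ech cohomology.

We claim that $t^ja$ lies in the image. By continuity, $a$ extends to a class $\tilde a\in H^m_{\Z_2}(W,W\cap Q)$ for some closed invariant neighborhood $W$ of $\Delta_X$. Let $Y$ be the complement of the interior of $W$. By hypothesis, $t^j$ is the image of a class $\tau\in H^j_{\Z_2}(X^2,Y)=H^j_{\Z_2}(W,W\cap Y)$. By excision, the product $\tau\tilde a$ lies in $H^{m+j}_{\Z_2}(X^2,Y\cup Q)$. It restricts to $t^ja$ on the diagonal, as claimed.

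So $t^ja=\sum_{2k\le m+j}t^{m+j-2k}\,\mathrm{St}(b_k)$ for some $b_k\in H^k(X,A)$. Let $k$ be minimal with $b_k\neq0$. The component of the right side in $H^k(X,A)[t]$ is $t^{m+j-k}b_k\ne0$. Hence $k=m$, and $2m\le m+j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cd}]
Take $\hat K=\Spin(16)$ in type $E_8$, and $\hat K=K$ otherwise.

\medskip\noindent\textbf{Step 1.}
Let $Z$ be a compact space with a free involution $\iota$. Suppose $\psi\colon Z\to\hat K$ satisfies $\psi(\iota z)=\psi(z)w$, where $w$ is an involutive lift of $w_0$. We claim that $t^q=0$ on $Z/\Z_2$.

Let $V$ be a real representation of $\hat K$ with $r=r(V)\ne0$. As in Lemma \ref{lem:adams}, the bundle $L^{\oplus r}$ is stably trivial, so $(1+t)^r=1$. If $2^\nu$ is the largest power of $2$ dividing $r$, this gives $t^{2^\nu}=0$. Outside type $E_8$, take $V$ from Proposition \ref{prop:split}. Then $\nu=\varphi(h(r))\le\varphi(s(G))$, and the claim follows.

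In type $E_8$, take $V=\R^{16}$. This proves the claim unless $w$ acts trivially on $V$, that is, unless $w=-1\in\Spin(16)$. In that case $\psi$ descends to a map $Z/\Z_2\to\SO(16)$, and $t$ is the pullback of the generator of $H^1(\SO(16))$. The sixteenth power of this generator vanishes \cite[Theorem 3D.2]{Hat02}.

\medskip\noindent\textbf{Step 2.}
Let $X\subsetneq\Lambda$ be closed, and let $Y\subset X^2\setminus\Delta_X$ be compact and invariant under the exchange $\iota$. We claim that $t^{q-1}=0$ on $Y/\Z_2$.

The set $X$ lies in the open cell of flags transverse to a point of $\Lambda\setminus X$. By Lemma \ref{lem:straight}, the map $\fl\circ v\colon Y\to\Flag(G)$ is nullhomotopic. Since $\hat K\to\Flag(G)$ is a finite covering, this map has a nullhomotopic lift $\psi\colon Y\to\hat K$. The function $c(y)=\psi(y)^{-1}\psi(\iota y)$ takes values in the finite set of lifts of $w_0$, and $c(\iota y)=c(y)^{-1}$. So $Y$ is partitioned into invariant open and closed sets $Y_w=c^{-1}\{w,w^{-1}\}$. If $w\ne w^{-1}$, the double cover $Y_w\to Y_w/\Z_2$ is trivial, and $t=0$ there.

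Suppose $w^2=1$. Let $Z$ be the unreduced suspension of $Y_w$, with the free involution $(y,u)\mapsto(\iota y,-u)$. Extend $\psi$ over the upper cone by a nullhomotopy, and over the lower cone by equivariance. By Step 1, $t^q=0$ on $Z/\Z_2$. Now $Z/\Z_2$ is the Thom space of $L\to Y_w/\Z_2$. The class $t$ is its Thom class, because it is non-zero on each compactified fiber. Under the Thom isomorphism, $t^q$ corresponds to $w_1(L)^{q-1}$. This proves the claim.

\medskip\noindent\textbf{Step 3.}
By Lemma \ref{lem:deleted}, every closed proper subset of $\Lambda$ has $\dim_{\Ft}\le q-1$. We may assume that $\Lambda$ has at least two points, so that $\Lambda=X_1\cup X_2$ for two such subsets. For closed $A\subset\Lambda$ and $m\ge q$, the exact sequence
\[
H^m\big(X_2,X_2\cap(X_1\cup A)\big)\to H^m(\Lambda,A)\to H^m(X_1,X_1\cap A)
\]
shows that $H^m(\Lambda,A)=0$.

Finally, let $\Gamma$ be a non-trivial torsion-free hyperbolic group. Then $\cd_{\Ft}\Gamma$ is the largest $n$ with $H^n(\Gamma;\Ft\Gamma)\neq0$, and $H^n(\Gamma;\Ft\Gamma)\cong\tilde H^{n-1}(\partial\Gamma)$ by Bestvina--Mess \cite{BM91}. If $\Gamma$ is Borel Anosov, apply the first assertion to its limit set.
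\end{proof}

\subsection{Negatively Curved Manifolds}

\begin{proof}[Proof of Theorem \ref{thm:manifold}]
(a) The limit map $\xi\colon\partial\tilde N\cong\Sph^{n-1}\to\Flag(G)$ is a transverse sphere, so Theorem \ref{thm:main} applies. The estimate for $\SL(d,\R)$ follows from $h(k)\le2\log_2k+1$.

(b) Corollary \ref{cor:odd} and Lemma \ref{lem:involution} give a map $\psi\colon\Sph^{n-1}\to K$ that satisfies \eqref{eq:equiv} and is homotopic to a lift of $\xi$. Let $V$ be the standard representation of $\SL(d,\R)$, or the adjoint representation of $E_8$. By the proof of Proposition \ref{prop:split}, $h(r(V))\le s(G)=n-1$.

We claim that $\psi$, viewed as a map to $\SO(V)$, is stably non-trivial. Otherwise it becomes nullhomotopic after adding a trivial summand to $V$. It then extends to $\Sph^n$, still satisfying \eqref{eq:equiv}, and this contradicts Lemma \ref{lem:adams}. As $4\mid n$, the Pontryagin number $p_{n/4}$ is injective on $\widetilde{\mathrm{KO}}(\Sph^n)\cong\Z$. So the vector bundle on $\Sph^n$ with clutching function $\psi$ has Pontryagin number $\lambda\neq0$.

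After passing to a double cover, assume $N$ is oriented. Pull the flat $G$-bundle back to the unit disk bundle $DN$. Over the unit tangent bundle $T^1N$, evaluating $\xi$ at the forward endpoint reduces its structure group to a minimal parabolic subgroup $P$. We obtain a map of pairs
\[
(DN,T^1N)\to(BG,BP).
\]
The group $P$ retracts onto the finite group $M$, so $p_{n/4}(V)$ defines a class in $H^n(BG,BP;\Q)$. Its pullback is a multiple of the Thom class of $TN$. Restricting to one fiber shows that the multiple is $\pm\lambda$. Restricting to the zero section then shows that $\pm\lambda\chi(N)$ is the Pontryagin number $p_{n/4}$ of the flat bundle on $N$ with fiber $V$. This vanishes by Chern--Weil theory, so $\chi(N)=0$.
\end{proof}

\section{Property (I) and Transverse 2-spheres}\label{sec:I}

Let $\F_\Theta$ be the self-opposite flag manifold associated to a non-empty subset $\Theta$ of the set $\Delta$ of simple restricted roots. Fix transverse points $x,z\in\F_\Theta$. Let $U$ be the unipotent radical of the stabilizer of $x$, and let
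\[
\Omega=\{u\in U: uz\text{ is transverse to }z\}.
\]
Following \cite{DGR24}, $\F_\Theta$ has \emph{Property (I)} if no connected component of $\Omega$ is preserved by $u\mapsto u^{-1}$. In that case there is no transverse $2$-sphere \cite[Lemma 2.7]{DGR24}.

A product of flag manifolds has Property (I) as soon as one factor does. It contains a transverse $2$-sphere as soon as all factors do. So Theorem \ref{thm:I} follows from the next statement, in which roots are numbered as in Bourbaki.

\begin{theorem}\label{thm:list}
Let $G$ be simple. Then $\F_\Theta$ has Property (I) in the following cases:
\begin{enumerate}[label=(\alph*)]
\item $G=\SL(d,\R)$, $d\equiv2\bmod4$, and $d/2\in\Theta$;
\item $G=\SO_0(p,p+1)$, $p\equiv1,2\bmod4$, and $p\in\Theta$;
\item $G=\Sp(2p,\R)$, and $\Theta$ contains an odd integer;
\item $G=\SO_0(p,p)$, $p\equiv2\bmod4$, and $\Theta$ contains a half-spin root;
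\item $G$ is split $E_7$, and $\Theta$ meets $\{2,5,7\}$;
\item $G=\SL(d,\R)$, $d\equiv3,4,5\bmod8$, and $\Theta=\Delta$;
\item $G$ is $E_{7(-25)}$, or $\SU(p,p)$ or $\SO^*(4p)$ with $p$ odd, and $\Theta$ contains the long simple root.
\end{enumerate}
In all other cases, up to local isomorphism, $\F_\Theta$ contains a transverse $2$-sphere.
\end{theorem}

For the split classical groups, compare \cite{Dey25,DGR24,KT24,ER25}. The use of symplectic forms below follows \cite{Tso20,KN26}.

\begin{proof}
\textbf{Property (I).}
In cases (a)--(e), the fundamental representation attached to the indicated root preserves a symplectic form $\omega$. Let $e$ span the extremal weight line fixed by the stabilizer of $z$. The function $\delta(u)=\omega(e,ue)$ has no zeros on $\Omega$, and $\delta(u^{-1})=-\delta(u)$. So no component is preserved.

In case (f), lift $U$, its opposite $U^-$, and $A=\exp\fa$ to the double cover of $\SL(d,\R)$. By the Bruhat decomposition, each $u\in\Omega$ lies in $U^-w(u)AU^-$ for a unique lift $w(u)\in\Spin(d)$ of $w_0$. The function $w$ is locally constant, and $w(u^{-1})=w(u)^{-1}$. A preserved component would thus give a lift with $w^2=1$. An involution of $\Spin(d)$ satisfies $4\mid r(\R^d)$. But $r(\R^d)\in\{\lfloor d/2\rfloor,\lceil d/2\rceil\}$, and neither number is divisible by $4$.

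In case (g), the unipotent radical for the long simple root is a Euclidean Jordan algebra of odd rank. Write $u\in U$ as $e^Xl$, with $X$ in this Jordan algebra and $l$ unipotent in the corresponding Levi subgroup. The Jordan determinant $\delta(u)=\det X$ has no zeros on $\Omega$. Since $u^{-1}=e^{-\Ad(l^{-1})X}l^{-1}$ and $l$ preserves the determinant, $\delta(u^{-1})=-\delta(u)$.

\medskip\noindent\textbf{Spheres for split groups.}
We use Lemma \ref{lem:embed} and the linear spheres of Section \ref{sec:construct}. Projections between flag manifolds preserve transversality, so it suffices to treat the maximal sets $\Theta$ that are not listed. By Theorem \ref{thm:main}, we may assume $s(G)=1$.

For $\SL(d,\R)$, the subgroup $\SO_0(k,k+2)$ with $k=\lfloor d/2\rfloor-1$ gives a sphere when only the middle root, or the middle pair of roots, is omitted. Suppose instead that $d\equiv3,4,5\bmod8$ and that $\{j,d-j\}$ is omitted, with $j<\lfloor d/2\rfloor$. Use $\SL(2,\C)\times\SL(d-4,\R)$, whose second factor is trivial or has a linear $2$-sphere. Scale the type in the first factor so that its positive double eigenvalue occupies positions $j$ and $j+1$.

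For $\SO_0(p,p+1)$ with the root $p$ omitted, use $\SO_0(p-1,p+1)$. For $\Sp(2p,\R)$ with the odd roots omitted, use $\SL(2,\C)^{\lfloor p/2\rfloor}$. For $\SO_0(p,p)$ with both half-spin roots omitted, use $\SO_0(p-2,p)$.

In $E_7$, the roots orthogonal to a $D_4$ subsystem form a system of type $3A_1$. So a linear $3$-sphere of generic type for $\SO_0(4,4)$ gives a transverse sphere in some $\F_\Theta$ with $|\Delta\setminus\Theta|=3$. By case (e), the omitted roots must be $2,5,7$.

\medskip\noindent\textbf{Spheres for non-split groups.}
Complex groups are covered by Theorem \ref{thm:main}. In each row below, the subgroup has the same real rank as $G$, and it has a linear $2$-sphere whose type can be chosen regular for $G$.
\begin{center}
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{|l|l|}\hline
$G$ & Subgroup\\\hline
$\SL(n,\mathbb{H})$;\quad $E_{6(-26)}$ & $\SL(n,\C)$;\quad $\SL(3,\C)$\\
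$\SO_0(p,q)$, $q\ge p+2$;\quad $E_{6(-14)}$ & $\SO_0(p,p+2)$;\quad $\SO_0(2,4)$\\
$\Sp(p,q)$, $q\ge p$;\quad $F_{4(-20)}$ & $\SL(2,\C)^p$;\quad $\SL(2,\C)$\\
$\SU(p,q)$ with $q>p$, and $\SO^*(4p+2)$ & $\SU(p,p+1)$\\
$\SU(p,p)$ and $\SO^*(4p)$, $p$ even & $\SU(p,p)$\\
$E_{6(2)}$, $E_{7(-5)}$, $E_{8(-24)}$ & $\SO_0(4,4)$\\\hline
\end{tabular}
\end{center}
By the classification of real forms, only the groups in (g) remain. Each has restricted root system $C_p$ with $p$ odd, where $p=3$ for $E_{7(-25)}$, and contains $\SU(p,p)$ with the same restricted roots. The subgroup $\SU(p-1,p-1)$ has a linear $2$-sphere of type $(d_1,\dots,d_{p-1},0)$. This gives a transverse sphere when only the long simple root is omitted.
\end{proof}

\section{Further Questions}

Our results determine how large a transverse sphere can be. They do not decide which transverse spheres are limit sets, and in particular they do not settle Sambarino's question. Theorem \ref{thm:manifold}(b) shows that a group action imposes conditions beyond transversality.

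\begin{question}
Is there a closed hyperbolic $3$-manifold whose fundamental group is Borel Anosov in some $\SL(d,\R)$? Is the cohomological dimension of torsion-free Borel Anosov subgroups of $\SL(d,\R)$ bounded independently of $d$?
\end{question}

For split classical groups with $s(G)\ge8$, there is a gap between Theorems \ref{thm:main} and \ref{thm:cd}. Both proofs are also blind to odd torsion.

\begin{question}
Does every compact transverse subset of $\Flag(G)$ have covering dimension at most $s(G)$?
\end{question}

\end{document}
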